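\documentclass[11pt,letterpaper]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Hm}{H_\infty}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Optimal Approximate Duality for Inner Product\\ via the Min-Entropy of Convolutions}
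\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the approximate duality conjecture in its sharp form. If the inner product of two independent random vectors in $\F_2^n$ has bias $\varepsilon$, then it is constant on a rectangle of probability at least $2^{-C\sqrt{n\log(1/\varepsilon)}}$, where $C$ is universal. The exponent is optimal up to the value of $C$ for every $\varepsilon\in[2^{-n},1)$. For constant $\varepsilon$, it replaces the exponent $n/\log n$ of Ben-Sasson, Lovett, and Ron-Zewi by $\sqrt n$.

The theorem extends to finite abelian groups of bounded exponent. It implies that a matching vector family in $\Z_m^n$ has at most $2^{O_m(\sqrt n)}$ members. It also implies that a Boolean function of rank $r$ over $\F_2$ and information complexity $I$ has deterministic communication complexity $O(\sqrt{r(I+1)})$.

These results follow from a formula for the min-entropy of a convolution. For independent $X_1,\ldots,X_k$ in a finite abelian group of bounded exponent, the min-entropy of $X_1+\cdots+X_k$ is within a constant factor of the minimum, over subgroups $V$, of $\log|V|+\sum_i\Hm(X_i\bmod V)$. The constant does not depend on $k$, the order of the group, or the distributions. The one deep result used in the proof is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and Tao.
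\end{abstract}

\section{Introduction and Main Results}\label{sec:intro}

What must two independent random vectors look like if their inner product is predictable? Let $X,Y\in\F_2^n$ be independent, and call $|\E(-1)^{\ip XY}|$ their bias. All logarithms are to base two. In determining the information complexity of inner product, Cai and Zhu~\cite{CZ} showed that predictability costs entropy: if $\ip XY$ can be guessed from $Y$ with error $\eta$, then $H(X)+H(Y)\le(1+2\eta)n+O(1)$. At zero error they obtain an exact structure, namely supports contained in a translate of a subspace and in its orthogonal complement. At positive error the entropy bound gives no structure, and it is vacuous once $H(X)+H(Y)\le n$. The structural question is whether bias always comes with a large rectangle $\cA\times\cB$ on which the inner product is exactly constant.

Sparse vectors limit how large this rectangle can be. Suppose all coordinates of $X$ and $Y$ are independent and equal to one with probability $p\le1/2$. The bias is $\varepsilon=(1-2p^2)^n$, while a rectangle with constant inner product has probability at most $(1-p)^n$. The latter quantity is $2^{-\Theta(\sqrt{n\log(1/\varepsilon)})}$.

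The approximate duality conjecture says that this example is the worst one. The problem was introduced by Ben-Sasson and Ron-Zewi~\cite{BZ}, and the sharp form is stated in Lovett's survey~\cite{LovettSurvey}. The best general bound we know of is due to Ben-Sasson, Lovett, and Ron-Zewi~\cite{BLZ}. For $\varepsilon\ge2^{-\sqrt n}$, they find a rectangle of probability $2^{-O(n/\log n)}$. Their proof assumed the polynomial Freiman--Ruzsa (PFR) conjecture, which is now a theorem~\cite{GGMT1,GGMT2}.

We prove the conjecture for every $\varepsilon$, and in every finite abelian group of bounded exponent. As in~\cite{CZ}, the statement about inner products is derived from a statement about convolutions. The convolution bound of~\cite{CZ} says that a long sum has min-entropy at least the average Shannon entropy of one summand, up to an additive constant. The true min-entropy can be larger by a factor equal to the number of summands, and approximate duality depends on this factor. We determine the min-entropy up to a multiplicative constant.

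\subsection{Main results}

Throughout, $m\ge2$ is an integer and $G$ is a finite abelian group with $mg=0$ for all $g\in G$. For a subgroup $V$, let $\pi_V:G\to G/V$ be the quotient map.

\paragraph{Min-entropy of convolutions.}
Write $\Hm(X)=-\log\max_x\Pr[X=x]$. There is an obvious way for a sum of independent variables to take one value with large probability: each summand lands in its most likely coset of a subgroup $V$, after which at most $|V|$ values of the sum remain. The first theorem says that this mechanism always gives the right order of magnitude for the min-entropy.

\begin{theorem}[Min-entropy of a convolution]\label{thm:conv}
Let $X_1,\ldots,X_k$ be independent random elements of $G$, and let $h=\Hm(X_1+\cdots+X_k)$.
\begin{enumerate}
\item[(a)] There is a constant $C_1=O(m^4)$, depending only on $m$, such that
\begin{equation}\label{eq:conv}
h\ \le\ \min_{V\le G}\Bigl(\log|V|+\sum_{i=1}^k\Hm(\pi_VX_i)\Bigr)\ \le\ C_1h.
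\end{equation}
\item[(b)] For every $\delta\in(0,1]$ there is $c=c(m,\delta)>0$ such that, if the $X_i$ are identically distributed, then some subgroup $V$ satisfies
\begin{equation}\label{eq:conv-iid}
\log|V|+ck\,\Hm(\pi_VX_1)\le(1+\delta)h.
\end{equation}
\end{enumerate}
\end{theorem}

\paragraph{Approximate duality in finite abelian groups.}
Let $\widehat G$ be the group of characters of $G$. Their values are $m$th roots of unity.

\begin{theorem}[Approximate duality]\label{thm:duality}
There is a constant $C_2=C_2(m)$ with the following property. Let $X\in G$ and $Y\in\widehat G$ be independent, and put $N=\log|G|$. Suppose that
\[
\E\Re\bigl(\omega\,Y(X)\bigr)\ge2^{-\tau}
\]
for some $\tau>0$ and some complex number $\omega$ of modulus one. Then there are sets $\cA\subseteq G$ and $\cB\subseteq\widehat G$, and a root of unity $\zeta$ with $\Re(\omega\zeta)>0$, such that $y(x)=\zeta$ for all $(x,y)\in\cA\times\cB$ and
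\begin{equation}\label{eq:duality}
\Pr[X\in\cA]\Pr[Y\in\cB]\ge2^{-C_2(\sqrt{N\tau}+\tau)}.
\end{equation}
\end{theorem}

\paragraph{Resolution of the binary conjecture.}
The case $G=\F_2^n$ reads as follows.

\begin{corollary}[Binary inner product]\label{cor:binary}
Let $X,Y\in\F_2^n$ be independent, and suppose that $\Pr[\ip XY=b]\ge(1+\varepsilon)/2$, where $b\in\F_2$ and $0<\varepsilon\le1$. Then $\ip xy=b$ throughout a rectangle $\cA\times\cB$ with
\[
\Pr[X\in\cA]\Pr[Y\in\cB]\ge2^{-C\sqrt{n\log(1/\varepsilon)}},
\]
where $C$ is a universal constant.
\end{corollary}

The conjecture is the special case in which $X$ and $Y$ are uniform on sets. Proposition~\ref{prop:sharp} shows that the corollary fails for $C<1/2$, at every $\varepsilon\in[2^{-n},1)$. The corollary also covers the predictors considered in~\cite{CZ}. If $z(Y)$ guesses $\ip XY$ with error $\eta<1/2$, apply it to $(X,1)$ and $(Y,z(Y))$ in $\F_2^{n+1}$ with $\varepsilon=1-2\eta$. This gives a rectangle on which the predictor never errs.

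\paragraph{Consequences.}
For a total Boolean function $f$, let $\CC(f)$ be its deterministic communication complexity. Let $\IC(f)$ be the supremum, over input distributions $\mu$, of the internal information complexity of $f$ under $\mu$ with average error $1/20$. Let $\disc(f)$ be the minimum over $\mu$ of the discrepancy $\max_R|\sum_{(x,y)\in R}\mu(x,y)(-1)^{f(x,y)}|$, where $R$ ranges over rectangles.

\begin{corollary}[Communication and information]\label{cor:cc}
If the matrix of $f$ has rank $r\ge1$ over $\F_2$, then
\[
\CC(f)=O\Bigl(\sqrt{r\log(2/\disc(f))}\Bigr).
\]
In particular, $\CC(f)=O(\sqrt{r(\IC(f)+1)})$ and $\CC(f)=O(\sqrt{r\log(2\rank_{\mathbb R}f)})$.
\end{corollary}

Up to repeated rows and columns, the functions of $\F_2$-rank at most $n$ are the restrictions of $n$-bit inner product to product domains. Thus, on every such domain, protocols that may err still need $\Omega(\CC(f)^2/n)-1$ bits of information.

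A matching vector family of size $k$ in $\Z_m^n$ consists of vectors $u_1,\ldots,u_k$ and $v_1,\ldots,v_k$ such that $\ip{u_i}{v_j}=0$ if and only if $i=j$.

\begin{corollary}[Matching vector families]\label{cor:mv}
Every matching vector family in $\Z_m^n$ has size at most $2^{O_m(\sqrt n)}$.
\end{corollary}

The locally decodable code built from such a family~\cite{DGY} encodes $k$ symbols into $m^n$ symbols. For fixed $m$, its length is therefore at least $2^{\Omega(\log^2k)}$.

\begin{corollary}[Dispersers of low rank are extractors]\label{cor:ext}
Suppose that $f$ has $\F_2$-rank at most $n$ and is nonconstant on every rectangle whose sides both have size at least $2^k$. If $X,Y$ are independent and have min-entropy at least $k+s$, where $s>0$, then $|\E(-1)^{f(X,Y)}|\le2^{-s^2/(C^2n)}$.
\end{corollary}

\subsection{Related work}

Ben-Sasson and Ron-Zewi~\cite{BZ} showed that PFR implies approximate duality with an arbitrarily small linear loss in the exponent, and used this to turn dispersers into extractors. Ben-Sasson, Lovett, and Ron-Zewi~\cite{BLZ} reduced the loss to $n/\log n$ and applied it to communication complexity. Bhowmick, Dvir, and Lovett~\cite{BDL} extended the method to $\Z_m$ and bounded matching vector families by $2^{O_m(n/\log n)}$. These results became unconditional with~\cite{GGMT1,GGMT2}. Our three applications follow the routes laid out in these papers, with Theorem~\ref{thm:duality} as the new input.

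Square-root bounds are known in settings with real geometry or positivity. Lovett~\cite{LovettRoot} proved $\CC(f)=O(\sqrt r\log r)$ for real rank $r$, and Sudakov and Tomon~\cite{ST} removed the logarithm. Corollary~\ref{cor:cc} improves on the latter only when the $\F_2$-rank is smaller than the real rank by more than a logarithmic factor. Hunter, Milojevi\'c, Sudakov, and Tomon~\cite{HMST} obtained the exponent $\sqrt{n\log(1/\varepsilon)}$ for set families with an $\varepsilon$ fraction of disjoint pairs.

The convolution bound of Cai and Zhu~\cite{CZ} holds in all discrete groups and loses only an additive constant. Theorem~\ref{thm:conv} requires bounded exponent and loses a multiplicative constant, but it is two-sided. Neither result is used to prove the other. Theorem~\ref{thm:conv} is an inverse Littlewood--Offord theorem. The theorems of Tao and Vu~\cite{TV}, Nguyen and Vu~\cite{NV}, and Tao~\cite{TaoInv} concern point probabilities that are polynomially small in $k$, whereas here the probability may be arbitrarily small. Cohen~\cite{Cohen} also uses PFR to find subspaces outside the regime of small doubling, for a sum of two variables.

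Several of our tools are borrowed. Lemma~\ref{lem:pair} combines PFR with the entropic Balog--Szemer\'edi--Gowers lemma~\cite{TaoEnt,GGMT1}, and the use of a minimizer of a penalized entropy functional follows~\cite{GGMT1}. Conditioning on random observations to weaken correlations is the pinning method of Montanari~\cite{Montanari} and Raghavendra and Tan~\cite{RT}. Lemma~\ref{lem:concentrated} ends with the estimate of Chor and Goldreich~\cite{CG}. Lemma~\ref{lem:nearly} and the rank-halving steps adapt arguments of Nisan and Wigderson~\cite{NW}. The new step is Theorem~\ref{thm:hom} on random homomorphisms, together with the reduction of convolutions to it.

\subsection{Organization}

Section~\ref{sec:overview} describes the argument over $\F_2$, and Section~\ref{sec:prelim} records the entropy facts and the form of PFR that we use. Section~\ref{sec:conv} proves Theorem~\ref{thm:conv}, Section~\ref{sec:duality} proves approximate duality, and Section~\ref{sec:apps} derives the applications. The appendices give the extremal examples and a protocol construction.

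\section{Technical Overview}\label{sec:overview}

\subsection{From bias to a concentrated sum}

Let $X,Y\in\F_2^n$ have bias $2^{-\tau}$. Replacing each vector by a sum of $2j$ independent copies leaves a bias of at least $2^{-4j^2\tau}$, by Jensen's inequality. For $j$ a small multiple of $\sqrt{n/\tau}$, this is too much bias for two sources of high min-entropy. Hence one of the two $j$-fold sums, say the sum of copies of $X$, has min-entropy at most $0.6n$.

Theorem~\ref{thm:conv}(b) now gives a subspace of dimension at most $0.8n$, one of whose cosets contains $X$ with probability $2^{-O(n/j)}=2^{-O(\sqrt{n\tau})}$. We restrict $X$ to this coset and repeat in the smaller space. A preliminary pruning keeps the bias from falling much. Since the dimension drops geometrically, the first round dominates the total cost. The essential point is that Theorem~\ref{thm:conv} divides the entropy of the sum by the full number $j$ of summands.

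\subsection{From a concentrated sum to a random linear map}

Suppose $X_1+\cdots+X_k$ takes some value with probability $2^{-h}$, and condition on this event. A short calculation shows that every partial sum then has Shannon entropy at most $h$. Regard the conditioned summands as the columns of a random linear map $W:\F_2^k\to\F_2^n$. Each value $W(t)$ has entropy at most $h$, although the entropy of $W$ itself can be far larger.

We show that, on an event of probability $2^{-O(h)}$, such a map is constant modulo a subspace $V$ of dimension $O(h)$. On that event all $k$ summands lie in prescribed cosets of $V$. The summands were originally independent, so the costs of these $k$ requirements add up to $O(h)$. This is \eqref{eq:conv}.

\subsection{Finding one subgroup without accumulating losses}

One could compare sums of $1,2,4,\ldots$ summands and apply PFR where the growth stalls. This involves $\log k$ scales, and a constant loss at each scale is too expensive. Evaluating $W$ at a uniform $t$ leaves only one scale, because the sum of two independent uniform vectors is again uniform.

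Let $f$ be the average entropy of $W(t)$. If revealing two random values of $W$ lowers the entropy of a third by a constant factor, we reveal them, at cost at most $2f$. Otherwise, $W(t)$ and $W(u)$ are nearly independent, while their sum $W(t+u)$ has the same average entropy as each of them. PFR then supplies a subspace of dimension about $f$ that absorbs most of the entropy, and we pass to the quotient. In either case we pay $O(f)$ and reduce $f$ by a constant factor, so the total payment is $O(h)$.

\section{Preliminaries}\label{sec:prelim}

All random variables take finitely many values. We write $P_A$ for the distribution of $A$, $H$ for Shannon entropy, $I$ for mutual information, and $D(\cdot\Vert\cdot)$ for Kullback--Leibler divergence. The notation $(A\mid E)$ means $A$ conditioned on the event $E$. Subgroups, quotients, and the dual of $G$ are again annihilated by $m$. Constants in $O_m(\cdot)$ depend only on $m$.

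We use the chain rule, data processing, and the following standard facts. If $B$ is a function of $A_1$ and also a function of $A_2$, then $I(A_1;A_2)\ge H(B)$, that is,
\begin{equation}\label{eq:submod}
H(A_1,A_2)+H(B)\le H(A_1)+H(A_2).
\end{equation}
For distributions $P,Q$ on the same set,
\begin{equation}\label{eq:minent}
\Hm(Q)\le\sum_aP(a)\log\frac1{Q(a)}=H(P)+D(P\Vert Q).
\end{equation}
Expanding the definitions gives
\begin{align}
D(P_{A_1,\ldots,A_L}\Vert Q_1\times\cdots\times Q_L)
&=\sum_{l}D(P_{A_l}\Vert Q_l)+\Bigl(\sum_lH(A_l)-H(A_1,\ldots,A_L)\Bigr),\label{eq:product}\\
\sum_zP_Z(z)\,D(P_{A\mid Z=z}\Vert Q)&=I(A;Z)+D(P_A\Vert Q).\label{eq:mixture}
\end{align}
The bracket in \eqref{eq:product} is nonnegative. Finally, adding an independent summand cannot decrease min-entropy.

The entropic Ruzsa distance between random elements $A,B$ of $G$ is
\[
d[A;B]=H(A'-B')-\tfrac12H(A)-\tfrac12H(B),
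\]
where $A',B'$ are independent copies of $A,B$. Let $U_V$ be uniform on $V$.

\begin{theorem}[Entropic PFR; Gowers, Green, Manners, and Tao~\cite{GGMT2}]\label{thm:pfr}
For any random elements $A,B$ of $G$, there is a subgroup $V$ such that $d[A;U_V]$ and $d[B;U_V]$ are both at most $C_0m^3\,d[A;B]$, where $C_0$ is an absolute constant.
\end{theorem}

For $m=2$ this is the main result of~\cite{GGMT1}. Put $K=\max\{1,2C_0m^3\}$.

\begin{corollary}\label{cor:pfr}
For every random element $A$ of $G$, there is a subgroup $V$ with
\[
H(\pi_VA)\le K\,d[A;A],\qquad\log|V|\le H(A)+K\,d[A;A].
\]
\end{corollary}

\begin{proof}
For any subgroup $V$, an independent $U_V$ satisfies $H(A-U_V)=H(\pi_VA)+\log|V|$. Hence
\[
2d[A;U_V]=2H(\pi_VA)+\log|V|-H(A).
\]
The right-hand side is at least $\log|V|-H(A)$. It is also at least $H(\pi_VA)$, because $H(A)\le H(\pi_VA)+\log|V|$. Apply Theorem~\ref{thm:pfr} with $B=A$.
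\end{proof}

\section{Min-Entropy of Convolutions on Groups of Bounded Exponent}\label{sec:conv}

We begin with two lemmas about dependent pairs. They give the structure theorem for random homomorphisms, from which we deduce both parts of Theorem~\ref{thm:conv}.

\subsection{Subgroups from nearly independent pairs}

\begin{lemma}[Finding a subgroup]\label{lem:pair}
Let $A,B$ be jointly distributed random elements of $G$. Put $Z=A+B$ and
\[
\Delta=3I(A;B)+2H(Z)-H(A)-H(B).
\]
There are subgroups $V_z$, one for each value of $Z$, such that
\[
\sum_zP_Z(z)\,H(\pi_{V_z}A\mid Z=z)\le K\Delta,
\qquad
\sum_zP_Z(z)\log|V_z|\le H(A)+K\Delta.
\]
\end{lemma}

\begin{proof}
Let $(A_1,B_1)$ and $(A_2,B_2)$ be copies of $(A,B)$ that have the same sum $Z$ and are conditionally independent given $Z$. Their joint entropy is $2H(A,B)-H(Z)$. The difference $A_1-A_2=B_2-B_1$ is a function of $(A_1,A_2)$ and also of $(B_1,B_2)$. By \eqref{eq:submod},
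\[
H(A_1-A_2)\le2H(A)+2H(B)-2H(A,B)+H(Z)=2I(A;B)+H(Z).
\]
Moreover, $H(A\mid Z)=H(A,B)-H(Z)=H(A)+H(B)-I(A;B)-H(Z)$. Therefore
\[
\sum_zP_Z(z)\,d\bigl[(A\mid Z=z);(A\mid Z=z)\bigr]=H(A_1-A_2\mid Z)-H(A\mid Z)\le\Delta.
\]
Apply Corollary~\ref{cor:pfr} to each $(A\mid Z=z)$, average over $z$, and use $H(A\mid Z)\le H(A)$.
\end{proof}

The second lemma lets a subgroup found for one variable serve for another.

\begin{lemma}[Transferring a subgroup]\label{lem:transfer}
For jointly distributed random elements $A,B$ of $G$ and any subgroup $V$,
\[
H(\pi_VB)\le2H(\pi_VA)+I(A;B)+H(A+B)-H(A).
\]
\end{lemma}

\begin{proof}
Write $\pi=\pi_V$ and $Z=A+B$. Since $\pi B=\pi Z-\pi A$, we have $H(\pi Z)\ge H(\pi B)-H(\pi A)$. Also,
\[
H(Z\mid\pi Z)\ge H(Z\mid\pi Z,B)=H(A\mid\pi A,B)\ge H(A\mid B)-H(\pi A).
\]
Adding the two bounds gives $H(Z)\ge H(\pi B)-2H(\pi A)+H(A)-I(A;B)$.
\end{proof}

\subsection{Random homomorphisms of low entropy}

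Let $T$ be a finite abelian group. For a random homomorphism $W$ defined on $T$, put
\[
f(W)=\frac1{|T|}\sum_{t\in T}H(W(t)).
\]
In the next theorem, $\pi_V\circ W$ is treated as a single random variable with values in $\Hom(T,G/V)$.

\begin{theorem}[Structure of a random homomorphism]\label{thm:hom}
For every random homomorphism $W:T\to G$, there is a subgroup $V\le G$ such that
\[
\log|V|+\Hm(\pi_V\circ W)\le15K\,f(W).
\]
\end{theorem}

\begin{proof}
Let $M=15K$. Consider the finitely many pairs $(E,V)$, where $E$ is an event of positive probability determined by $W$ and $V$ is a subgroup. Choose a pair minimizing
\[
\Phi(E,V)=\log\frac1{\Pr[E]}+\log|V|+M\,f(\pi_V\circ W\mid E).
\]
Comparison with the sure event and the trivial subgroup gives $\Phi(E,V)\le Mf(W)$. Set $W'=(\pi_V\circ W\mid E)$. It suffices to show that $f(W')=0$. In that case $\pi_V\circ W$ is almost surely constant on $E$, so $\Hm(\pi_V\circ W)\le\log(1/\Pr[E])$, and the theorem follows.

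We first record what minimality gives. Let $Z$ be any function of $W'$, and let $V_z$ be any subgroups of $G/V$. Compare $(E,V)$ with the pair consisting of $E\cap\{Z=z\}$ and the preimage of $V_z$ in $G$. Averaging over $z$ yields
\begin{equation}\label{eq:minimal}
Mf(W')\le H(Z)+\sum_zP_Z(z)\Bigl(\log|V_z|+M\,f(\pi_{V_z}\circ W'\mid Z=z)\Bigr).
\end{equation}

Let $s,t,u$ be independent and uniform in $T$. Below, entropies are computed for fixed $s,t,u$, and $\E$ averages over these three elements. Define
\[
f_0=\E H(W'(s)),\qquad
f_1=\E H(W'(t)\mid W'(s)),\qquad
f_2=\E H(W'(u)\mid W'(s),W'(t)).
\]
Then $f(W')=f_0\ge f_1\ge f_2\ge0$.

\emph{Revealing two values.}
Apply \eqref{eq:minimal} with $Z=(W'(s),W'(t))$ and trivial subgroups. Averaging over $s,t$ gives $Mf_0\le f_0+f_1+Mf_2$, and hence
\begin{equation}\label{eq:gap}
f_0-f_2\le2f_0/M.
\end{equation}

\emph{Passing to a quotient.}
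For fixed $s,t$, apply Lemma~\ref{lem:pair} in $G/V$ to $A=W'(t)$ and $B=W'(s-t)$, whose sum is $Z=W'(s)$. The pair $(t,s-t)$ is uniform on $T^2$. Thus $\E I(A;B)=f_0-f_1$, and each of $H(A),H(B),H(Z)$ has average $f_0$. It follows that $\E\Delta=3(f_0-f_1)$. The resulting subgroups $V_z$ depend on $s,t,z$, but not on $u$, and satisfy
\begin{align}
\E\sum_zP_Z(z)\,H(\pi_{V_z}W'(t)\mid Z=z)&\le3K(f_0-f_1),\label{eq:absorb}\\
\E\sum_zP_Z(z)\log|V_z|&\le f_0+3K(f_0-f_1).\label{eq:size}
\end{align}
Conditional on $Z=z$, Lemma~\ref{lem:transfer} applied to $W'(t)$ and $W'(u)$ gives
\begin{align*}
H(\pi_{V_z}W'(u)\mid Z=z)\le{}&2H(\pi_{V_z}W'(t)\mid Z=z)+I(W'(t);W'(u)\mid Z=z)\\
&+H(W'(t+u)\mid Z=z)-H(W'(t)\mid Z=z).
\end{align*}
Average over $z$ and then over $s,t,u$. The first term on the right is bounded by \eqref{eq:absorb}. The mutual information averages to $f_1-f_2$. The last two terms cancel, since $(s,t+u)$ and $(s,t)$ are both uniform on $T^2$. As $K\ge1$, we obtain
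\begin{equation}\label{eq:newf}
\E\sum_zP_Z(z)\,f(\pi_{V_z}\circ W'\mid Z=z)\le6K(f_0-f_1)+(f_1-f_2)\le6K(f_0-f_2).
\end{equation}

Now apply \eqref{eq:minimal} with $Z=W'(s)$ and these subgroups, and average over $s,t$. By \eqref{eq:size}, \eqref{eq:newf}, and \eqref{eq:gap},
\[
15Kf_0\le2f_0+(3K+6KM)(f_0-f_2)\le\bigl(2+\tfrac25+12K\bigr)f_0.
\]
Since $K\ge1$, this forces $f_0=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}(a)}

Let $g_0$ be a most likely value of $X_1+\cdots+X_k$, so that it has probability $2^{-h}$. Let $(\widetilde X_1,\ldots,\widetilde X_k)$ be $(X_1,\ldots,X_k)$ conditioned on the sum being $g_0$. Conditioning on an event of probability $2^{-h}$ gives
\begin{equation}\label{eq:condcost}
D(P_{\widetilde X_1,\ldots,\widetilde X_k}\Vert P_{X_1}\times\cdots\times P_{X_k})=h.
\end{equation}
It also turns the min-entropy of the total into a Shannon-entropy bound for all partial sums.

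\begin{lemma}[Partial sums after conditioning]\label{lem:partial}
For every $J\subseteq\{1,\ldots,k\}$, we have $H(\sum_{i\in J}\widetilde X_i)\le h$.
\end{lemma}

\begin{proof}
Let $Q_1$ be the distribution of $\sum_{i\in J}X_i$, and let $Q_2$ be the distribution of $g_0-\sum_{i\notin J}X_i$. By independence, $\sum_{i\in J}\widetilde X_i$ has distribution $P(g)=2^hQ_1(g)Q_2(g)$. Therefore
\[
h=\sum_gP(g)\log\frac{P(g)}{Q_1(g)Q_2(g)}=D(P\Vert Q_1)+D(P\Vert Q_2)+H(P)\ge H(P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}(a)]
Fix a subgroup $V$. With probability $2^{-\sum_i\Hm(\pi_VX_i)}$, every summand lies in its most likely coset. The sum then lies in one fixed coset, which has $|V|$ elements. This proves the first inequality in \eqref{eq:conv}.

For the second, let $T=\Z_m^k$ and $W(t)=\sum_it_i\widetilde X_i$. This is a well-defined random homomorphism because $m$ annihilates $G$. Representing each $t_i$ in $\{0,\ldots,m-1\}$, we have
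\[
W(t)=\sum_{l=1}^{m-1}\ \sum_{i:\,t_i\ge l}\widetilde X_i.
\]
Lemma~\ref{lem:partial} gives $f(W)\le(m-1)h$. The homomorphism $\pi_V\circ W$ and the tuple $(\pi_V\widetilde X_i)_i$ determine each other. Theorem~\ref{thm:hom} therefore supplies a subgroup $V$ with
\[
\log|V|+\Hm(\pi_V\widetilde X_1,\ldots,\pi_V\widetilde X_k)\le15K(m-1)h.
\]
The unconditioned probability of any event is at least $2^{-h}$ times its conditioned probability. Hence, by independence,
\[
\sum_i\Hm(\pi_VX_i)=\Hm(\pi_VX_1,\ldots,\pi_VX_k)\le h+\Hm(\pi_V\widetilde X_1,\ldots,\pi_V\widetilde X_k).
\]
Thus \eqref{eq:conv} holds with $C_1=15Km$.
\end{proof}

\subsection{Identically distributed summands}

To control the coefficient of $\log|V|$, we first find a subgroup of nearly the right size that absorbs almost all the entropy of a block of summands. Part (a) is applied only to the remainder.

\begin{proof}[Proof of Theorem~\ref{thm:conv}(b)]
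Put $L=\lceil12KC_1/\delta\rceil$ and $c=1/(L2^{L+1})$. If $ck\le1$, the trivial subgroup works, because $\Hm(X_1)\le h$. Otherwise, let $i_0=\lfloor k/(L2^L)\rfloor$, so that $i_0\ge ck$.

Write $S_i=X_1+\cdots+X_i$ and $\widetilde S_i=\widetilde X_1+\cdots+\widetilde X_i$. By Lemma~\ref{lem:partial}, every $H(\widetilde S_i)$ lies in $[0,h]$. By telescoping, some $i\in\{i_0,2i_0,\ldots,2^{L-1}i_0\}$ satisfies
\begin{equation}\label{eq:plateau}
H(\widetilde S_{2i})-H(\widetilde S_i)\le h/L.
\end{equation}
Set $A=\widetilde S_i$, $B=\widetilde S_{2i}-\widetilde S_i$, and $Z=A+B$. The conditioned summands are exchangeable, so $A$ and $B$ have the same distribution.

Since $2iL\le k$, there are $L$ disjoint blocks of $2i$ summands. By \eqref{eq:condcost}, \eqref{eq:product}, and exchangeability, each block has divergence at most $h/L$ from its unconditioned distribution. Data processing gives $D(P_{A,B}\Vert P_{S_i}\times P_{S_i})\le h/L$. Another use of \eqref{eq:product} yields
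\begin{equation}\label{eq:weakdep}
I(A;B)+D(P_A\Vert P_{S_i})\le h/L.
\end{equation}
By \eqref{eq:plateau} and \eqref{eq:weakdep}, Lemma~\ref{lem:pair} applies with $\Delta\le5h/L$. Let $V_z$ be the subgroups it provides.

We now return to the unconditioned sum $S_i$. We have
\[
I(A;Z)=H(Z)-H(B\mid A)=H(\widetilde S_{2i})-H(\widetilde S_i)+I(A;B).
\]
Equations \eqref{eq:mixture}, \eqref{eq:plateau}, and \eqref{eq:weakdep} thus give $\sum_zP_Z(z)D(P_{A\mid Z=z}\Vert P_{S_i})\le2h/L$. For each $z$, \eqref{eq:minent} and data processing give
\[
\Hm(\pi_{V_z}S_i)\le H(\pi_{V_z}A\mid Z=z)+D(P_{A\mid Z=z}\Vert P_{S_i}).
\]
Consequently,
\[
\sum_zP_Z(z)\,\Hm(\pi_{V_z}S_i)\le\frac{7Kh}L,
\qquad
\sum_zP_Z(z)\log|V_z|\le h+\frac{5Kh}L.
\]

For each $z$, apply part (a) in $G/V_z$ to the images of $X_1,\ldots,X_i$. This gives a subgroup $V'_z$ of $G$ containing $V_z$ such that
\[
\log|V'_z|+i\,\Hm(\pi_{V'_z}X_1)\le\log|V_z|+C_1\Hm(\pi_{V_z}S_i).
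\]
The average of the right-hand side is at most $h+12KC_1h/L\le(1+\delta)h$. Since $i\ge ck$, some $V'_z$ satisfies \eqref{eq:conv-iid}.
\end{proof}

\section{Approximate Duality}\label{sec:duality}

Throughout this section, $X\in G$ and $Y\in\widehat G$ are independent, and $N=\log|G|$. Conditioning on a rectangle preserves their independence. The canonical identification of $G$ with the dual of $\widehat G$ makes their roles symmetric.

\subsection{Concentrated sums and regular rectangles}

\begin{lemma}[Bias forces a concentrated sum]\label{lem:concentrated}
Suppose that $|\E Y(X)|\ge2^{-\tau}$. For $j\ge1$, let $S$ be the sum of $j$ independent copies of $X$, and let $S'$ be the product of $j$ independent copies of $Y$. Then
\[
\Hm(S)+\Hm(S')\le N+8j^2\tau.
\]
\end{lemma}

\begin{proof}
Let $R$ be the difference of two independent copies of $S$, and let $R'$ be the quotient of two independent copies of $S'$. Take $X,Y,R,R'$ mutually independent. Jensen's inequality, applied twice, gives
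\[
\E Y(R)=\E_Y\bigl|\E_XY(X)\bigr|^{2j}\ge2^{-2j\tau},
\qquad
\E R'(R)=\E_R\bigl|\E_YY(R)\bigr|^{2j}\ge2^{-4j^2\tau}.
\]
On the other hand, Cauchy--Schwarz and Parseval's identity give
\[
\E R'(R)=\sum_{y\in\widehat G}P_{R'}(y)\,\E y(R)
\le\Bigl(|G|\sum_yP_{R'}(y)^2\sum_xP_R(x)^2\Bigr)^{1/2}
\le2^{(N-\Hm(R)-\Hm(R'))/2}.
\]
Finally, $\Hm(R)\ge\Hm(S)$ and $\Hm(R')\ge\Hm(S')$.
\end{proof}

Restricting to a coset could destroy the bias. The next lemma prevents this. For a rectangle $\mathcal R$ of positive probability, write $\mu(\mathcal R)$ for its probability and
\[
\beta(\mathcal R)=\E\bigl[\Re(\omega Y(X))\mid(X,Y)\in\mathcal R\bigr].
\]

\begin{lemma}[A regular rectangle]\label{lem:regular}
Suppose that $\E\Re(\omega Y(X))\ge2^{-\tau}$, and let $0<\lambda<1$. There is a rectangle $\mathcal R=\cA\times\cB$ with $\mu(\mathcal R)\ge2^{-\tau/\lambda}$ and $\beta(\mathcal R)\ge2^{-\tau}$ such that every subrectangle of positive probability of the form $\cA'\times\cB$ or $\cA\times\cB'$ has $\beta\ge(1-\lambda)2^{-\tau}$.
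\end{lemma}

\begin{proof}
Choose $\mathcal R$ maximizing $\beta(\mathcal R)\mu(\mathcal R)^\lambda$. The maximum is at least $2^{-\tau}$, and both factors are at most one. This gives the first two claims.

Let $\cA'\subseteq\cA$ have relative probability $\alpha\in(0,1)$; the case $\alpha=1$ is immediate. Maximality gives $\beta((\cA\setminus\cA')\times\cB)\le(1-\alpha)^{-\lambda}\beta(\mathcal R)$. Hence
\[
\alpha\,\beta(\cA'\times\cB)\ge\bigl(1-(1-\alpha)^{1-\lambda}\bigr)\beta(\mathcal R)\ge(1-\lambda)\alpha\,\beta(\mathcal R),
\]
where the last step uses concavity of $x^{1-\lambda}$. Subsets of $\cB$ are handled in the same way.
\end{proof}

\subsection{Nearly constant pairings}

\begin{lemma}\label{lem:nearly}
Suppose that $\E\Re(\omega Y(X))\ge2^{-\tau}$, where $N\ge1$ and $0<N\tau\le1/(2m^2)$. Then $y(x)=\zeta$ on a rectangle of probability at least $2^{-3m\sqrt{N\tau}}$, for some $\zeta$ with $\Re(\omega\zeta)>0$.
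\end{lemma}

\begin{proof}
Let $\zeta$ be a most likely value of $Z=Y(X)$, and let $\eta=\Pr[Z\ne\zeta]$. An independent copy $Z'$ differs from $Z$ with probability at least $\eta$. Since $1-\cos(2\pi/m)\ge8/m^2$,
\[
2\tau\ge1-2^{-2\tau}\ge1-|\E Z|^2=\E\bigl[1-\Re(Z\overline{Z'})\bigr]\ge8\eta/m^2.
\]
Thus $\eta\le m^2\tau/4\le1/8$. As $\tau\le1/8$ and $2^{-\tau}\le(1-\eta)\Re(\omega\zeta)+\eta$, we have $\Re(\omega\zeta)>0$.

Put $u=m\sqrt{N\tau/2}$, so that $u\le1/2$ and $u^2\ge2N\eta$. Define
\[
\cA=\{x:\Pr[Y(x)\ne\zeta]\le u/(2N)\}.
\]
Markov's inequality gives $\Pr[X\in\cA]\ge1-u$. Fix $x_0\in\cA$. Choose $x_1,\ldots,x_r\in\cA$ greedily so that the differences $x_l-x_0$ generate the same subgroup as $\cA-x_0$. Each choice at least doubles the subgroup generated so far, so $r\le N$.

Let $\cB=\{y:y(x_l)=\zeta\text{ for }0\le l\le r\}$. By the union bound, $\Pr[Y\in\cB]\ge1-u$. Every $y\in\cB$ is trivial on $\cA-x_0$, and hence equals $\zeta$ on $\cA$. The rectangle has probability at least $(1-u)^2\ge2^{-4u}\ge2^{-3m\sqrt{N\tau}}$.
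\end{proof}

\subsection{Proof of the duality bound}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
We use induction on $|G|$, with $C_2$ sufficiently large in terms of $m$. The implicit constants below do not depend on $C_2$. Call $\log(1/p)$ the cost of an event of probability $p$.

The trivial group is immediate, so let $N\ge1$. If $N\tau\le1/(2m^2)$, Lemma~\ref{lem:nearly} applies. We may therefore assume that
\begin{equation}\label{eq:notsmall}
1\le m\sqrt{2N\tau}.
\end{equation}

\emph{Small groups.}
Suppose that $N\le40\tau$ or $N\le10\log m$. The sum
\[
\E\Re(\omega Y(X))=\sum_{x,\zeta}\Pr[X=x]\Pr[Y(x)=\zeta]\Re(\omega\zeta)
\]
has at most $m|G|$ terms, so one term is at least $2^{-\tau-N}/m$. For this term, $\Re(\omega\zeta)>0$, and the rectangle $\{x\}\times\{y:y(x)=\zeta\}$ costs at most $\tau+N+\log m$. By the case assumption and \eqref{eq:notsmall}, this is $\tau+O_m(\sqrt{N\tau})$.

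\emph{Reducing the group.}
Now suppose that $N>40\tau$ and $N>10\log m$. Apply Lemma~\ref{lem:regular} with $\lambda=\min\{\tau,1\}/100$, and condition on the resulting rectangle $\cA_0\times\cB_0$. The cost is at most $100\max\{\tau,1\}=O_m(\sqrt{N\tau})$. Since $\log(1/(1-\lambda))\le2\lambda\le0.02\tau$, any further restriction of one side leaves $\beta\ge2^{-1.02\tau}$.

Let $j=\lfloor\sqrt{N/(40\tau)}\rfloor\ge1$, so that $8j^2\tau\le N/5$. Apply Lemma~\ref{lem:concentrated} to the conditioned variables. One of $S,S'$ has min-entropy at most $0.6N$, and by symmetry we may assume it is $S$. Theorem~\ref{thm:conv}(b), with $\delta=1/3$, gives a subgroup $V$ such that
\[
\log|V|\le0.8N,\qquad
\Hm(\pi_VX\mid X\in\cA_0)\le\frac{0.8N}{cj}=O_m(\sqrt{N\tau}).
\]
Condition $X$ further on its most likely coset $a+V$. The two conditioning steps together cost at most $C'\sqrt{N\tau}$, where $C'$ depends only on $m$.

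Let $G_1$ be the subgroup generated by $V$ and $a$. Then $\log|G_1|\le0.8N+\log m\le0.9N$. The conditioned $X$ takes values in $G_1$, and the conditioned $Y$ restricts to an independent random character of $G_1$. This pair satisfies the hypothesis of the theorem with the same $\omega$ and with $1.02\tau$ in place of $\tau$.

Take the rectangle given by the induction hypothesis. Intersect its first side with $\cA_0\cap(a+V)$, and replace its second side by the characters in $\cB_0$ whose restrictions belong to that side. The pairing is constant on the resulting rectangle, with a value $\zeta$ satisfying $\Re(\omega\zeta)>0$. Using $\tau\le\sqrt{N\tau/40}$, its total cost is at most
\[
C'\sqrt{N\tau}+C_2\bigl(\sqrt{0.918\,N\tau}+1.02\tau\bigr)
\le(C'+0.97C_2)\sqrt{N\tau}+C_2\tau.
\]
This proves \eqref{eq:duality} once $C_2\ge34C'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:binary}]
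Let $\tau=\log(1/\varepsilon)$. If $\tau=0$, take the supports of $X$ and $Y$. If $0<\tau\le n$, identify $y$ with the character $x\mapsto(-1)^{\ip xy}$ and apply Theorem~\ref{thm:duality} with $\omega=(-1)^b$. The condition $\Re(\omega\zeta)>0$ means that $\zeta=(-1)^b$, and $\tau\le\sqrt{n\tau}$. If $\tau>n\ge1$, some $x$ satisfies
\[
\Pr[X=x]\Pr[\ip xY=b]\ge2^{-n-1}\ge2^{-2\sqrt{n\tau}},
\]
so we may take $\cA=\{x\}$ and $\cB=\{y:\ip xy=b\}$.
\end{proof}

\section{Communication, Matching Vectors, and Extractors}\label{sec:apps}

A Boolean matrix of $\F_2$-rank at most $n$ has a factorization $f(x,y)=\ip{u_x}{v_y}$ with $u_x,v_y\in\F_2^n$. Corollary~\ref{cor:binary} therefore applies to it under any product distribution.

\subsection{Deterministic communication}

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
Let $\tau=\log(2/\disc(f))\ge1$. We claim that every submatrix of rank at most $\rho$, where $\rho\ge1$, has a monochromatic rectangle of density $2^{-O(\sqrt{\rho\tau})}$.

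If $\tau\ge\rho$, take all copies of the most frequent row, together with the columns carrying its more frequent value. This rectangle has density at least $2^{-\rho-1}$. If $\tau<\rho$, apply the definition of discrepancy to the uniform distribution on the submatrix. It gives a rectangle whose density and bias are both at least $2^{-\tau}$. Corollary~\ref{cor:binary}, applied inside that rectangle, proves the claim. Lemma~\ref{lem:protocol} then gives $\CC(f)=O(\sqrt{r\tau})$.

Braverman and Weinstein~\cite{BW} proved that, under every distribution $\mu$, the logarithm of the reciprocal discrepancy is $O(I+1)$, where $I$ is the information complexity under $\mu$ with error $1/20$. Thus $\tau=O(\IC(f)+1)$. A sign matrix of real rank $R$ has discrepancy $\Omega(R^{-1/2})$ under every distribution (see~\cite{LovettRoot}), so also $\tau=O(\log(2\rank_{\mathbb R}f))$.
\end{proof}

\subsection{Matching vector families}

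\begin{proof}[Proof of Corollary~\ref{cor:mv}]
For a nonempty $J\subseteq\{1,\ldots,k\}$ and $a\in\Z_m$, consider the matrix $(a\ip{u_i}{v_j})_{i,j\in J}$. Let $G_a(J)\le\Z_m^J$ be the group generated by its rows, and put $N_a(J)=\log|G_a(J)|$. Then $N_a(J)\le n\log m$, and $N_a(J)$ cannot increase when $J$ shrinks.

We show that if $|J|\ge2m$, then there are $a$ with $N_a(J)>0$ and a subset $J'\subseteq J$ such that
\begin{equation}\label{eq:mvstep}
N_a(J')\le\tfrac34N_a(J),\qquad|J'|\ge2^{-O_m(\sqrt{N_a(J)})}|J|.
\end{equation}
Let $i,j$ be independent and uniform in $J$, and write $e(z)=\exp(2\pi\sqrt{-1}\,z/m)$. The matching property gives
\[
\sum_{a\in\Z_m}\E\,e(a\ip{u_i}{v_j})=m\Pr[\ip{u_i}{v_j}=0]=\frac m{|J|}\le\frac12.
\]
Every $a$ with $N_a(J)=0$, including $a=0$, contributes $1$ to this sum. Hence some $a$ with $N_a(J)>0$ has $|\E\,e(a\ip{u_i}{v_j})|\ge1/(2m)$. Fix this $a$, and write $G=G_a(J)$ and $N=N_a(J)\ge1$.

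If $N<2\log m$, the matrix has fewer than $m^2$ distinct rows. Let $J'$ be a largest set of indices with equal rows. For $i,j\in J'$, entry $(i,j)$ equals the diagonal entry $(j,j)$, which is zero. Thus $N_a(J')=0$ and $|J'|\ge|J|/m^2$.

If $N\ge2\log m$, regard row $i$ as an element of $G$ and column $j$ as the character $g\mapsto e(g_j)$. Theorem~\ref{thm:duality}, with $\tau=\log(2m)$ and a suitable $\omega$, gives sets $J_1,J_2\subseteq J$ of density $2^{-O_m(\sqrt N)}$ such that the matrix is constant on $J_1\times J_2$. Let $G'$ be generated by the rows indexed by $J_1$, and let $\varphi:G\to\Z_m^{J_2}$ be restriction to the columns in $J_2$. The image $\varphi(G')$ consists of constant vectors, so
\[
|G'|\le m\,|\ker\varphi|=m\,|G|/|\varphi(G)|.
\]
Now $G_a(J_1)$ is a quotient of $G'$, and $G_a(J_2)$ is a subgroup of $\varphi(G)$. Therefore $N_a(J_1)+N_a(J_2)\le N+\log m\le\frac32N$, and one of $J_1,J_2$ satisfies \eqref{eq:mvstep}.

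Starting from $J=\{1,\ldots,k\}$, repeat this step until $|J|<2m$. Over the steps that use a given $a$, the values $N_a$ decrease geometrically and are at least one. These steps are thus finite in number, and together they reduce $\log|J|$ by $O_m(\sqrt n)$. Summing over $a$ gives $\log k=O_m(\sqrt n)$.
\end{proof}

\subsection{Two-source extractors}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
Suppose the bias is $2^{-\tau}>0$. Corollary~\ref{cor:binary} gives a monochromatic rectangle whose sides each have probability at least $2^{-C\sqrt{n\tau}}$. By the min-entropy assumption, both sides have size at least $2^{k+s-C\sqrt{n\tau}}$. One side has size less than $2^k$, so $C\sqrt{n\tau}>s$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

A biased inner product of independent vectors is constant on a rectangle whose probability matches that in the sparse-vector example, up to a constant factor in the exponent. The reason is that subgroups determine the min-entropy of every convolution in a group of bounded exponent, again up to a constant factor. The proof avoids any dependence on the number of summands by working with all their linear combinations at once.

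We have not optimized the dependence on $m$, and the argument gives no useful bound over fields of large characteristic or over the reals. It does not improve the $O(\sqrt r)$ bound for the log-rank conjecture. Since the duality bound is sharp, an improvement of the exponent $\sqrt n$ for matching vector families will have to use more than the bias of the inner-product matrix.

\appendix

\section{Sharpness}\label{sec:sharp}

We verify the example from the introduction, which is a product-measure version of the sparse-vector example in~\cite{BLZ,LovettSurvey}.

\begin{proposition}[Sparse vectors]\label{prop:sharp}
For every $n\ge1$ and $\varepsilon\in[2^{-n},1)$, there are independent $X,Y\in\F_2^n$ with $\E(-1)^{\ip XY}=\varepsilon$ such that every rectangle with constant inner product has probability at most $2^{-\frac12\sqrt{n\log(1/\varepsilon)}}$.
\end{proposition}

\begin{proof}
Choose $p\in(0,1/2]$ with $(1-2p^2)^n=\varepsilon$. Let all coordinates be independent and equal to one with probability $p$. Then $\E(-1)^{\ip XY}=\varepsilon$ and $\log(1/\varepsilon)\le4p^2n$.

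Suppose the inner product is constant on a nonempty rectangle $\cA\times\cB$, and fix $(x_0,y_0)$ in it. The spans of $\cA-x_0$ and $\cB-y_0$ are orthogonal, so their codimensions sum to at least $n$. In an affine subspace of codimension $d$, some $d$ coordinates are determined by the others. Its probability is therefore at most $(1-p)^d$. The rectangle has probability at most $(1-p)^n\le2^{-pn}$, and $pn\ge\frac12\sqrt{n\log(1/\varepsilon)}$.
\end{proof}

The constant in Theorem~\ref{thm:conv}(a) must depend on $m$. Take $G=\Z_m$ with $m$ prime, let $k=\lceil\log m\rceil$, and let each $X_i$ be uniform on $\{0,1\}$. The sum has at most $k+1$ values, so $h\le\log(k+1)$. There are only two subgroups, and the minimum in \eqref{eq:conv} is $\min\{k,\log m\}=\log m$.

\section{From Monochromatic Rectangles to Protocols}\label{sec:protocol}

The following is the construction of Nisan and Wigderson~\cite{NW}, with rank taken over $\F_2$.

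\begin{lemma}\label{lem:protocol}
Let $f$ have $\F_2$-rank $r\ge1$, and let $\tau\ge1$. Suppose that, for each $\rho\ge1$, every submatrix of rank at most $\rho$ has a monochromatic rectangle of density at least $\gamma(\rho)=2^{-O(\sqrt{\rho\tau})}$. Then $\CC(f)=O(\sqrt{r\tau})$.
\end{lemma}

\begin{proof}
Let $\ell(\rho)$ be the largest number of protocol leaves needed for a submatrix of rank at most $\rho$. Clearly $\ell(1)=O(1)$. For $\rho\ge2$, delete repeated rows and columns from such a submatrix. At most $4^\rho$ entries remain.

Choose a monochromatic rectangle $\cA\times\cB$ of density at least $\gamma(\rho)$. It has rank at most one. By the Frobenius rank inequality, the rank of the rows in $\cA$ plus the rank of the columns in $\cB$ is at most $\rho+1$. If the rows have rank at most $(\rho+1)/2$, Alice announces whether her input lies in $\cA$. Otherwise, Bob announces whether his lies in $\cB$.

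A positive answer leaves a submatrix of rank at most $\lfloor(\rho+1)/2\rfloor$. A negative answer removes at least a $\gamma(\rho)$ fraction of the entries, and the players repeat. No entries survive $\lceil2\rho/\gamma(\rho)\rceil$ negative answers. Hence
\[
\ell(\rho)\le\lceil2\rho/\gamma(\rho)\rceil\;\ell\bigl(\lfloor(\rho+1)/2\rfloor\bigr).
\]
Taking logarithms and summing the geometric series gives $\log\ell(r)=O(\sqrt{r\tau})$. A protocol with $\ell$ leaves can be rebalanced to depth $O(\log\ell)$~\cite[Lemma~2.8]{KN}.
\end{proof}

\end{document}
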